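# ON THE SELF-SIMILAR ENTRY OF A CONE INTO WATER

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the fully nonlinear problem of a rigid circular cone entering water vertically at constant speed has a self-similar solution, for every angle of the cone. The same holds if the water initially fills a coaxial cone. The pressure is positive, and the free surface has a strictly convex profile that meets the solid tangentially. We also show that Wagner's formulas for the wetted radius and the impact force are asymptotically exact for blunt cones.

## 1. INTRODUCTION

This paper is about the existence of self-similar impact flows in three dimensions.

Let $\mathbf k$ be the upward unit vector in $R^3$ and $\vartheta$ the angle between $x$ and $\mathbf k$. Let $\alpha,\mu>0$, $\alpha+\mu<\pi$. A solid occupies the cone $\{\vartheta\le\alpha\}$. At time $0$ an ideal fluid of density 1 fills the cone $\{\vartheta>\pi-\mu\}$ and moves toward the solid with velocity $\mathbf k$. Without gravity and surface tension, the velocity $\mathbf v$, the pressure $P$ and the fluid region $\Omega(t)$ satisfy

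$$\begin{cases}\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla P,\quad \operatorname{div}\mathbf v=0,\quad\operatorname{curl}\mathbf v=0&\text{in }\Omega(t),\\ \mathbf v\cdot\mathbf n=0&\text{on the wetted solid},\\ P=0&\text{on the free surface},\\ \mathbf v\to\mathbf k&\text{at infinity},\end{cases}\tag{1.1}$$

and the free surface moves with the fluid. Here $\mathbf n$ is the unit normal pointing out of the fluid. For $\mu=\pi/2$ this is the entry of a cone into still water, seen from the cone. For $\alpha=\pi/2$ it is the impact of a liquid cone on a wall.

The two dimensional problem, the entry of a wedge, was formulated by Wagner [18] in 1932. It was studied through conformal mapping by Garabedian [9] and Dobrovol'skaya [6], and a rigorous theory was developed by Fraenkel, McLeod and Keady [8, 7]. The problem of the cone goes back to Shiffman and Spencer [17] in 1951, who derived general properties of the flow and approximated the force. It has since been treated by formal asymptotics [16, 11], by computation [2] and by experiment [13]. To our knowledge, existence has not been proved for any cone angle, and the asymptotic formulas have not been justified from (1.1). In the absence of a solid, Wu [19] studied self-similar 2D waves with a crest, and a well-posedness theory allowing crests was given in [14, 20]. Recently, self-similar 2D capillary waves of small slope were constructed in [5] by regularization and degree theory; an axisymmetric version is outlined there.

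We start from the idea of [19]. When lengths scale like $t$, the free surface equation says that the Taylor coefficient $-\partial P/\partial\mathbf n$ is the curvature of the profile times the square of its arclength. The Taylor sign condition thus becomes convexity, and one can look for the curvature as a fixed point among convex profiles. In [19] the fixed point equation comes from an identity between holomorphic functions, which is not available in three dimensions. We replace that identity by the minimum principle for the pressure.

We derive the similarity equations in section 2, state our results in section 3, and prove them in section 5.

## 2. THE SIMILARITY EQUATIONS

Let $\Omega(t)=t\Omega$, $\mathbf v=\mathbf k+\nabla\psi(x/t)$, and let the pressure be $P(x/t)$. As is customary (see [12]), we use a modified potential:

$$\chi=\tfrac12|x-\mathbf k|^2-\psi,\qquad P=\chi-\tfrac12|\nabla\chi|^2=(x-\mathbf k)\cdot\nabla\psi-\psi-\tfrac12|\nabla\psi|^2.\tag{2.1}$$

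Then $t(\mathbf v_t+\mathbf v\cdot\nabla\mathbf v)=-\nabla^2\psi\,\nabla\chi$, and (1.1) holds provided

$$\begin{cases}\Delta\chi=3\ \text{ in }\Omega,\qquad \partial_{\mathbf n}\chi=0\ \text{ on }\partial\Omega,\qquad\nabla\psi\to0\ \text{ at infinity},\\ P=0\ \text{ on the free surface}.\end{cases}\tag{2.2}$$

All our domains and potentials are axisymmetric. We write $(r,z)$ for cylindrical coordinates, $D\subset\{r>0\}$ for the meridian section of $\Omega$, and $dm=r\,dr\,dz$. The axis is not counted as part of $\partial D$.

We need three identities that use only the first line of (2.2). First,

$$\nabla P=\nabla^2\psi\,\nabla\chi,\qquad\Delta P=-|\nabla^2\psi|^2\quad\text{in }\Omega.\tag{2.3}$$

Second, in the $(r,z)$ plane the $2\times2$ matrix $S=\nabla\chi\otimes\nabla\chi+PI$ satisfies

$$\operatorname{div}_{r,z}S=(4-\chi_r/r)\nabla\chi.\tag{2.4}$$

Third, let $\zeta(s)$ be a smooth arc of $\partial D$ in arclength, with $\zeta''=\kappa\mathbf n$. On this arc $\nabla\chi=\chi_s\zeta'$. Differentiating gives $\mathbf n\cdot\nabla^2\chi\,\zeta'=\kappa\chi_s$, so

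$$-\partial_{\mathbf n}P=\kappa|\nabla\chi|^2.\tag{2.5}$$

On the free surface we will have $|\nabla\chi|=s$, and (2.5) is then equation (3.2) of [19].

## 3. SELF-SIMILAR AXISYMMETRIC IMPACT FLOWS

In the meridian plane let $e_0=(\sin\alpha,\cos\alpha)$, $e_1=(\sin\mu,-\cos\mu)$ and $J=\sin(\alpha+\mu)$. The wall $R_+e_0$ meets the undisturbed surface $\mathbf k+R_+e_1$ at

$$p=le_0=\mathbf k+de_1,\qquad l=J^{-1}\sin\mu,\quad d=J^{-1}\sin\alpha.$$

Let $m_0$ be the $m$-measure of the triangle with vertices $0,p,\mathbf k$. Then $2\pi m_0$ is the volume displaced by the solid. We use oblique coordinates $(a,b)$:

$$x=(a+l)e_0+be_1=\mathbf k+ae_0+(b+d)e_1,\qquad dr\,dz=J\,da\,db.$$

For a convex function $f:(0,\infty)\to[0,\infty)$ tending to $0$ at infinity, let

$$D=\{r>0,\ b>0,\ a<f(b)\},\qquad\Gamma=\{b>0,\ a=f(b)\}.\tag{3.1}$$

We write $D_0$ for the domain with $f=0$. Each $D$ is star-shaped about the vertex $0$. If $f(0+)<\infty$, the free boundary $\Gamma$ meets the wall at a point $A$. We then parametrize $\Gamma$ as $\zeta(s)$, with $s$ the arclength from $A$.

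The boundary condition for $\psi$ is $\partial_{\mathbf n}\psi=g:=(x-\mathbf k)\cdot\mathbf n$. We have $g=-\sin\alpha$ on the wall, and on $\Gamma$,

$$e_0\cdot\mathbf n\,ds=J\,db,\qquad g\,ds=J\big(f-(b+d)f'\big)db\ge0.\tag{3.2}$$

If $f(0+)$ and $m(D\setminus D_0)$ are finite, then $b^2f(b)\to0$ at infinity. The divergence theorem, applied to $x-\mathbf k$ on the triangle and on $D\setminus D_0$, then gives

$$\int_{\partial D}g\,r\,ds=3\big(m(D\setminus D_0)-m_0\big).\tag{3.3}$$

Our results are the following.

**Theorem 3.1** (Existence). *Let $\alpha,\mu>0$, $\alpha+\mu<\pi$. There are a convex function $f$, continuous on $[0,\infty)$, smooth on $(0,\infty)$ and $O(b^{-2})$ at infinity, and a function $\psi\in C^1(\overline\Omega)$, that solve (2.2) in the domain (3.1). The function $\psi$ is smooth on $\overline\Omega$ away from the vertex and the contact circle. Moreover:*

1. *$\nabla\psi\in L^2(\Omega)\cap L^\infty(\Omega)$. At infinity, $\psi=o(|x|^{-1})$, $\nabla\psi=O(|x|^{-3/2})$ and $P\to0$.*
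2. *$P>0$ in $\Omega$. On $\Gamma$, $\chi=s^2/2$ and $-\partial_{\mathbf n}P=s^2\kappa>0$.*
3. *$m(D\setminus D_0)=m_0$.*
4. *The contact angle is zero: the distance from $\zeta(s)$ to the wall is $O(s^2)$ as $s\to0$.*

In particular we obtain a solution of (1.1) for $t>0$. It takes the initial data, since $\partial\Omega(t)$ lies within distance $Ct$ of the initial surface and $\int_{\Omega(t)}|\mathbf v-\mathbf k|^2=t^3\int_\Omega|\nabla\psi|^2$.

By 2 and 4, the tangent of $\Gamma$ turns strictly from $-e_0$ to $e_1$. So it is vertical at exactly one point, the turnover point. Let $r_*$ be the radius of this point and $r_A$ the radius of $A$. The force on the solid at time $t$ is $Ft^2\mathbf k$, where $F=\int P\,\mathbf k\cdot\mathbf n\,dS$, taken over the wetted part of the solid.

**Theorem 3.2** (Wagner's Law). *Let $\mu=\pi/2$, $\alpha<\pi/2$ and $\epsilon=\cot\alpha$. Every solution with the properties in Theorem 3.1 satisfies $1<\epsilon r_*<3/2$ and $r_A\le2r_*$. Along any family of such solutions, as $\epsilon\to0$,*

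$$\epsilon r_*\to\frac4\pi,\qquad\epsilon r_A\to\frac8\pi,\qquad\epsilon^3F\to\frac{256}{\pi^3}.$$

## 4. DISCUSSION

We first explain the construction. For a given convex profile we solve the linear problem in the first line of (2.2) and compute $P$. We then form a new profile, which bends only where $P$ is positive:

$$f''=N\min(1,P_+).$$

This acts like a small surface tension of negative sign. The additive constant in $P$ is chosen to conserve volume, much as the constant in [19] is chosen to fix the total turning of the profile.

At a fixed point the boundary is straight wherever $P<0$, so $\partial_{\mathbf n}P=0$ there by (2.5). Since $P$ is superharmonic, this forces $P\ge0$. (In steady cavity flow, the link between convexity and the sign of the pressure is Brillouin's principle [3].) Now $P\ge0$ means $|\nabla\sqrt{2\chi}|\le1$. This Lipschitz bound holds however thin the jet along the wall may be, and it allows us to let $N\to\infty$.

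The same bound explains why the contact angle vanishes, unlike that of the wedge [7]. It implies that $\{\sqrt{2\chi}<t\}$ has volume $O(t^3)$. A positive angle along the contact circle would give volume of order $t^2$.

The constants in Theorem 3.2 are those of the formal theory [16, 11]. We do not prove uniqueness or stability of the flows in Theorem 3.1, and Theorem 3.2 needs neither.

## 5. THE PROOFS OF THE THEOREMS

We use standard interior and boundary estimates for elliptic equations without comment. $B_R$ is the ball of radius $R$ about $0$. In sections 5.1–5.4, $\alpha$ and $\mu$ are fixed and constants may depend on them.

### 5.1. The map $T$ and its fixed point

**Lemma 5.1.** *Let $w$ be axisymmetric and harmonic in part of a cone $\{\vartheta>\vartheta_0\}$, $0<\vartheta_0<\pi$, with finite Dirichlet integral and zero Neumann data on the lateral boundary.*

1. *If $w$ is defined near the vertex, then $\nabla w\to0$ at the vertex.*
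2. *If $w$ is defined near infinity, then $w=c+c'|x|^{-1}+w_1$, where $\nabla^jw_1=o(|x|^{-1-j})$ for $j=0,1,2$.*

*Proof.* Expand $w$ in the axisymmetric Neumann eigenfunctions $Y_j(\vartheta)$ of the spherical cap. Write the eigenvalues as $\lambda_j(\lambda_j+1)$, $0=\lambda_0<\lambda_1<\cdots$. In the first case only the powers $|x|^{\lambda_j}$ occur. In the second, only a constant and the powers $|x|^{-1-\lambda_j}$ occur. This gives 2, and it gives 1 once we know $\lambda_1>1$.

Differentiating the equation for $Y_1$ shows that $Y_1'(\vartheta)\cos\varphi$, with $\varphi$ the azimuth, is a Dirichlet eigenfunction of the cap with the same eigenvalue. Its extension by zero has mean zero on the sphere and is not a spherical harmonic. Hence $\lambda_1(\lambda_1+1)>2$. □

Fix a large $N$. Let $I=[1/N,N]$ and $\mathcal X=\{\rho\in C(I):0\le\rho\le N\}$. For $\rho\in\mathcal X$ define $D$ by (3.1) with

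$$f(b)=\int_I(y-b)_+\rho(y)\,dy,$$

and let $\mathcal V(\rho)=m(D\setminus D_0)$. The functional $\mathcal V$ is continuous and strictly increasing. Also $\mathcal V(0)=0$, and $\mathcal V(N)>m_0$ for $N$ large.

The domain $\Omega$ is Lipschitz, and outside a ball it coincides with a circular cone with vertex $\mathbf k$. The function $g$ is bounded with compact support. By the Sobolev inequality and the Lax–Milgram theorem, there is a unique harmonic $\psi\in L^6(\Omega)$ with $\nabla\psi\in L^2(\Omega)$ and $\partial_{\mathbf n}\psi=g$. Define $\chi$ and $P$ by (2.1), and let $P_\rho(b)$ be the value of $P$ at the point $(f(b),b)$ of $\Gamma$.

**Lemma 5.2.** *We have $\psi\in C^1(\overline\Omega)$. The map $\rho\mapsto P_\rho$ is continuous from $\mathcal X$ to $C(I)$, and its range is bounded in $C^{1/2}(I)$.*

*Proof.* Away from $0$ and $A$ the boundary is $C^{1,1}$ and $g$ is Lipschitz, so $\psi\in W^{2,q}$ locally, for all $q<\infty$. At $0$ we apply Lemma 5.1 to $z+\psi$.

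Near $A$, $D$ is a sector of opening $\beta\le\alpha+\mu<\pi$, and $\chi_{rr}+\chi_{zz}=3-\chi_r/r$ with zero Neumann data. In such a sector, an $H^1$ solution with right hand side in $L^q$ is $W^{2,q}$ near the corner if $q\ge2$ and $2-2/q<\pi/\beta$ [10, section 4.4]. We use this first with $q=2$, and then with some $q>2$. So $\psi\in C^1(\overline\Omega)$.

Let $\theta$ be smooth and nondecreasing, with $\theta(a)=0$ for $a\le-l/2$ and $\theta(0)=1$. The map $(a,b)\mapsto(a+\theta(a)f(b),b)$ takes $D_0$ onto $D$. It is the identity outside a fixed compact set that avoids the axis. It and its inverse are bounded in $C^{1,1}$ uniformly on $\mathcal X$, and depend continuously on $\rho$ in $C^1$. Hence the pullback of $\psi$ is bounded, and continuous in $\rho$, in the energy norm. By the $W^{2,q}$ estimates it is bounded in $C^{1,1/2}$ near $\{a=0,\ b\in I\}$. The remaining assertions follow. □

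We now define

$$T[\rho]=N\min\big(1,(P_\rho-\ell)_+\big),\qquad\text{where }\ell\text{ is such that }\mathcal V(T[\rho])=m_0.$$

Such an $\ell$ exists in $[\min P_\rho-1,\max P_\rho]$. The functions obtained from different $\ell$ are ordered and $\mathcal V$ is strictly increasing, so $T[\rho]$ is uniquely determined. This uniqueness and Lemma 5.2 show that $T:\mathcal X\to\mathcal X$ is continuous with relatively compact range. By Schauder's theorem, $T$ has a fixed point.

We take this fixed point and replace $\psi$ by $\psi+\ell$, which replaces $P$ by $P-\ell$. Then

$$f''=N\min(1,P_+)\ \text{ on }I,\qquad f''=0\ \text{ off }I,\qquad m(D\setminus D_0)=m_0.\tag{5.1}$$

**Proposition 5.3.** *At the fixed point, $P\ge0$ in $\overline\Omega$.*

*Proof.* By (3.3) and (5.1) the total flux of $\psi$ is zero. So $c'=0$ in Lemma 5.1, applied with vertex $\mathbf k$. By (2.1) and (2.3), $P$ is bounded and

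$$\nabla\psi=o(|x|^{-2}),\qquad\nabla P=o(|x|^{-2})\quad\text{at infinity}.\tag{5.2}$$

Consider a point of $\partial D\setminus\{0,A\}$ where $P<0$. By (5.1), $\partial D$ is straight near this point. So $P$ is smooth there, and $\partial_{\mathbf n}P=0$ by (2.5).

Let $\delta>0$ and $G=(-P-\delta)_+$. Let $\eta$ be smooth, equal to $0$ near the vertex and the contact circle, and equal to $1$ near infinity. The field $\eta^2G^2\nabla P$ is $C^1$ on $\overline\Omega$ and tangent to $\partial\Omega$. By (5.2) it has no flux at infinity. Integrating its divergence and using (2.3), we get

$$\int_\Omega\eta^2G^2|\nabla^2\psi|^2=\int_\Omega\big(2\eta G^2\nabla\eta\cdot\nabla P-2\eta^2G|\nabla P|^2\big)\le\tfrac12\sup G^3\int_\Omega|\nabla\eta|^2.$$

A point and a circle have zero capacity in $R^3$, so the right side can be made arbitrarily small. Thus $G\nabla^2\psi\equiv0$. But $\nabla^2\psi$ is analytic, and it is not identically zero, because $\nabla\psi\to0$ at infinity while $g\ne0$ on the wall. So $G\equiv0$ for every $\delta>0$. □

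### 5.2. A priori estimate

In this section constants do not depend on $N$. The parallelogram $(0,f(b))\times(0,b)$ lies in $D\setminus D_0$, so its measure is at most $m_0$. By convexity, $b|f'(b)|\le2f(b/2)$. Therefore

$$f(b)+b|f'(b)|\le\frac{C}{b(1+b)}.\tag{5.3}$$

By Proposition 5.3 we may define $u=\sqrt{2\chi}$, and $u$ is 1-Lipschitz along paths in $D$. Let $U=u(0)$. Since $D$ is star-shaped,

$$|\nabla\chi|\le u,\qquad|u(x)-U|\le|x|.\tag{5.4}$$

It remains to bound $U$. Fix a smooth $\eta(b)$, equal to $0$ for $b\le1$ and to $1$ for $b\ge2$. Let

$$\omega=\tfrac12\eta(b)|x-\mathbf k|^2,\qquad v=\chi-\omega.$$

Then $v=-\psi$ for $b\ge2$. The next lemma is the usual truncation estimate for equations with measure data [4].

**Lemma 5.4.** *For all $\lambda>0$,*

$$\int_{\{|v-v(0)|<\lambda\}}|\nabla v|^2\,dm\le C\lambda.\tag{5.5}$$

*Proof.* Let $\varphi=\max(-\lambda,\min(v-v(0),\lambda))$. We integrate by parts, using (5.2) at infinity:

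$$\int_D\nabla v\cdot\nabla\varphi\,dm=\int_D(\Delta\omega-3)\varphi\,dm-\int_\Gamma\varphi\,\partial_{\mathbf n}\omega\,r\,ds.$$

Here $\Delta=\partial_r^2+r^{-1}\partial_r+\partial_z^2$. We show that each of three regions contributes at most $C\lambda$.

For $b\le1$ we have $\omega=0$, and $m(D\cap\{b\le1\})\le m(D_0\cap\{b\le1\})+m_0\le C$.

By (5.3), the region $1\le b\le2$ is uniformly bounded and $|f'|\le C$ there. Also $|\Delta\omega|\le C/r$ there.

For $b\ge2$ we have $\Delta\omega=3$ and $\partial_{\mathbf n}\omega=g$. By (3.2), an integration by parts, (5.3) and (5.1),

$$\int_{\Gamma\cap\{b\ge2\}}g\,r\,ds\le C\int_2^\infty(f-bf')\,b\,db\le C\Big(f(2)+\int_2^\infty fb\,db\Big)\le C.\qquad\square$$

**Proposition 5.5.** *Let $X$ be a $C^1$ vector field with compact support in $\{r>0,\ b>0\}$. For $N$ large,*

$$\Big|\int_D\big(S:\nabla X+(4-\chi_r/r)\nabla\chi\cdot X\big)\,dr\,dz\Big|\le C_X\frac{1+U^2}{N}.\tag{5.6}$$

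*Moreover $U\le C$ for $N$ large.*

*Proof.* By (2.4) and $\partial_{\mathbf n}\chi=0$, the integral equals $\int_\Gamma P\,X\cdot\mathbf n\,ds$. Let $b_1\le b\le b_2$ on the support of $X$, and take $N$ so large that $[b_1,b_2]\subset I$. On that part of $\Gamma$, (5.1) and (5.4) give

$$0\le P\le(1+P)\min(1,P)\le C_X(1+U^2)f''/N.$$

By (5.3), $ds\le C_X\,db$ there, and $\int_{b_1}^{b_2}f''\le|f'(b_1)|\le C_X$. This proves (5.6).

By (5.3), the arcs $\Gamma\cap\{1\le b\le2\}$ lie in a fixed compact subset of $\{r>0,\ b>0\}$. Take $X=\varphi e_0$, where $\varphi\ge0$ is fixed and equals $1$ on this set. By (3.2), $\int_D\operatorname{div}_{r,z}X\,dr\,dz\ge J$.

Let $K=D\cap\operatorname{supp}X$. On $K$, (5.4) gives $|\chi-U^2/2|\le C(1+U)$, and hence $|v-v(0)|\le C(1+U)$. So (5.5) gives $\int_K|\nabla\chi|^2\,dr\,dz\le C(1+U)$. Since

$$|S-\tfrac12U^2I|\le C\big(1+U+|\nabla\chi|^2\big)\quad\text{on }K,$$

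we get from (5.6)

$$\tfrac12JU^2\le C(1+U)+C(1+U^2)/N.$$

Hence $U\le C$ for $N$ large. □

### 5.3. The limit and the regularity of the free surface

We now write $f_N,\chi_N,D_N$ for the objects above. By (5.3), (5.4) and Proposition 5.5, there is a subsequence along which $\chi_N(0)$ converges, $f_N\to f$ locally uniformly on $(0,\infty)$, and $\chi_N\to\chi$ in $C^\infty_{loc}(\Omega)$. Here $\Omega$, $D$ and $\Gamma$ are defined by the convex function $f$. At this stage $f(0+)$ may be infinite.

In the limit we have $\Delta\chi=3$, $P\ge0$, (5.3) and (5.4). We also have (5.5), by Fatou's lemma. The indicator functions of $D_N$ converge almost everywhere, and $\chi_N,\nabla\chi_N$ are uniformly bounded on bounded sets. So dominated convergence gives

$$\int_D(\nabla\chi\cdot\nabla\varphi+3\varphi)\,dm=0,\tag{5.7}$$

$$\int_D\big(S:\nabla X+(4-\chi_r/r)\nabla\chi\cdot X\big)\,dr\,dz=0,\tag{5.8}$$

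for all compactly supported Lipschitz functions $\varphi$ on the plane and all $X$ as in Proposition 5.5. Identity (5.8) is a weak form of the pressure condition, of the domain variation type used in [1]. Since $\Gamma$ is locally a Lipschitz graph, $\chi$ and $u$ are locally Lipschitz up to $\Gamma$.

**Lemma 5.6.** *We have $P>0$ in $\Omega$, $u>0$ on $\Gamma$, and $|d\chi/ds|=u$ almost everywhere on $\Gamma$.*

*Proof.* $P$ is superharmonic and nonnegative, so either $P>0$ or $P\equiv0$. If $P\equiv0$, then $\nabla\chi=x-c\mathbf k$ for a constant $c$, by (2.3) and symmetry. By (5.7) this field is tangent to the wall between $0$ and $p$, so $c=0$. It is also tangent to $\Gamma$. This is impossible, since $x\cdot\mathbf n\,ds=J(f+l-bf')\,db>0$ on $\Gamma$. So $P>0$.

Let $x_0\in\Gamma$. By convexity, $D$ contains a disc with $x_0$ on its boundary. Hopf's barrier gives $P\ge c|x-x_0|$, $c>0$, on the radius ending at $x_0$. On this radius we also have $2P\le u^2\le(u(x_0)+|x-x_0|)^2$. So $u(x_0)>0$.

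Near $x_0$, the function $\chi_r-i\chi_z$ of $r+iz$ is bounded and has a bounded $\bar\partial$ derivative. So it is the sum of a continuous Cauchy transform and a bounded holomorphic function. By Fatou's theorem in domains with rectifiable boundary [15, Chapter 6], $\nabla\chi$ has nontangential limits almost everywhere on $\Gamma$.

We apply the divergence theorem in $\{a<f(b)-\delta\}$ and let $\delta\to0$. Then (5.7) and (5.8) show that these limits satisfy $\nabla\chi\cdot\mathbf n=0$ and $S\mathbf n=0$. Hence $P=0$ almost everywhere on $\Gamma$. Integrating along the same shifted graphs shows that the tangential component of the limit of $\nabla\chi$ is $d\chi/ds$. So $|d\chi/ds|=u$. □

As in [19], we now use a Riemann mapping together with Jensen's inequality.

**Proposition 5.7.** *The curve $\Gamma$ is $C^\infty$, and $\chi$ is $C^\infty$ up to $\Gamma$.*

*Proof.* Fix $x_0=(f(b_0),b_0)\in\Gamma$. Let $\tilde f$ be convex and nonincreasing on $R$, equal to $f$ on an interval about $b_0$, and affine on each side of that interval. The tangent of its graph turns through a total angle $\pi M\le\alpha+\mu<\pi$.

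Let $Z$ map the upper half plane conformally onto the region $\{a<\tilde f(b)\}$ of the $(r,z)$ plane, with $Z(0)=x_0$ and $Z(\infty)=\infty$. By the Schwarz–Christoffel formula for domains of bounded boundary rotation [15, Chapter 3],

$$Z'(w)=c\exp\int\log(w-y)\,d\sigma(y).\tag{5.9}$$

Here $\pi\sigma$ measures the turning of the tangent. The measure $\sigma$ has compact support and mass $M$, and it is nonnegative because the complement of the region is convex. So $Z'$ is bounded on bounded sets.

Fix $q>1$ with $qM<1$. If $M>0$, Jensen's inequality gives, for real $\xi$,

$$|Z'(\xi)|^{-q}\le C\int|\xi-y|^{-qM}\,d\sigma(y).$$

So $|Z'|^{-q}\in L^1_{loc}(R)$. This is also clear if $M=0$.

Let $\tilde\chi=\chi\circ Z$ on a small half disc about $0$. By density, (5.7) holds for $H^1$ test functions supported near $x_0$. Hence $\tilde\chi$ is a weak solution of

$$\Delta_w\tilde\chi=|Z'|^2\,(3-\chi_r/r)\circ Z,\tag{5.10}$$

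with zero Neumann data on the real axis. The right side is bounded. By even reflection, $\tilde\chi\in C^{1,\gamma}$ up to the axis for every $\gamma<1$.

By Lemma 5.6, almost everywhere on the axis near $0$,

$$|Z'|=H:=|\partial_\xi\tilde\chi|\big/\sqrt{2\tilde\chi},$$

and $H\in C^\gamma$ for every $\gamma<1$. If $H(\xi_1)=0$, then $H\le C|\xi-\xi_1|^{1/q}$, which contradicts the integrability of $H^{-q}$. So $H>0$.

Thus the harmonic function $\log|Z'|$ given by (5.9) has $C^\gamma$ boundary values near $0$. It follows that $\log Z'\in C^\gamma$ up to the axis near $0$. That is, $Z\in C^{1,\gamma}$ and $Z'\ne0$ there.

Now suppose $Z,\tilde\chi\in C^{k,\gamma}$ with $k\ge1$. The right side of (5.10) is then $C^{k-1,\gamma}$, so $\tilde\chi\in C^{k+1,\gamma}$. Hence $\log H\in C^{k,\gamma}$ and $Z\in C^{k+1,\gamma}$. The proposition follows by induction. □

So $\partial_{\mathbf n}\chi=0$ and $P=0$ hold classically on $\Gamma$. Orient $\Gamma$ by increasing $b$. The derivative $du/ds$ is continuous and equals $\pm1$. Since $u>0$ and $\Gamma$ has infinite length as $b\to\infty$, we must have $du/ds=1$. Since $u>0$, the other end of $\Gamma$ has finite length.

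Thus $f(0+)<\infty$, the contact point $A$ exists, and

$$u(\zeta(s))=u_0+s,\qquad u_0\ge0.$$

By (5.7), $\chi$ is smooth up to the wall between $0$ and $A$, with $\partial_{\mathbf n}\chi=0$. By Lemma 5.1, $\nabla\chi\to0$ at the vertex. By Hopf's lemma and (2.5), $\kappa>0$ on $\Gamma$.

### 5.4. The contact point and the far field

A point of $D$ near $A$ can be joined to $A$ by moving in the direction $-e_1$ to the wall, and then along the wall. Hence

$$|u(x)-u_0|\le C|x-A|\quad\text{near }A.\tag{5.11}$$

**Lemma 5.8.** *We have $u_0=0$.*

*Proof.* Let $\beta\in[0,\alpha+\mu]$ be the angle of $D$ at $A$. Take $x_j\in\Gamma$, $x_j\to A$, and let $t_j$ be the distance from $x_j$ to the wall. By convexity, the domains $(D-x_j)/t_j$ converge to a domain $D_\infty$. It is a sector of opening $\beta$ if $\beta>0$, and a strip of width 1 if $\beta=0$.

Along a subsequence, the functions $(\chi(x_j+t_jy)-\chi(x_j))/t_j$ converge in $C^1_{loc}(D_\infty)$ to a harmonic function $w$ of two variables. We have $|\nabla w|\le u_0$, and by (5.7) $w$ has zero Neumann data in the weak sense. We claim that $w$ is constant.

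If $\beta>0$, we map the sector onto a half plane and reflect. This gives an entire harmonic function of growth $O(|y|^{\beta/\pi})$, which is constant.

If $\beta=0$, reflection and Liouville's theorem show that $\nabla w$ is a constant vector parallel to the strip. Let $\xi=(A-x)\cdot e_0$ and $\xi_j=\xi(x_j)$. In (5.7) take $\varphi$ supported, within $D$, in the tip near $A$. Let it equal $1$ for $\xi\le\xi_j$, equal $0$ for $\xi\ge\xi_j+t_j$, and be linear in between. The first term of (5.7) has absolute value $t_j(r_A|\nabla w|+o(1))$. The second is $O(\xi_jt_j)=o(t_j)$. So $\nabla w=0$, and the claim is proved.

It follows that the rescaled matrices $S$ converge boundedly to $\frac12u_0^2I$. We use (5.8) with the fields $X((x-x_j)/t_j)$, where $X$ is supported in the open unit disc. Dividing by $t_j$ and passing to the limit, we get $u_0^2\int_{D_\infty}\operatorname{div}X=0$. Since $0\in\partial D_\infty$, we can choose $X$ so that the integral is not zero. □

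Thus $\nabla\chi\to0$ at $A$, and $\psi\in C^1(\overline\Omega)$. Part 2 of Theorem 3.1 is proved. On $\Gamma$ we now have

$$V(s):=\nabla\psi(\zeta(s))=\zeta-\mathbf k-s\zeta',\qquad V'=-s\kappa\mathbf n.\tag{5.12}$$

**Lemma 5.9.** *Parts 1 and 3 of Theorem 3.1 hold.*

*Proof.* By (5.3), as $s\to\infty$ we have $s=b+O(1)$, $\int_s^\infty\kappa=O(s^{-3})$ and $V\cdot\mathbf n=g=O(s^{-2})$. So (5.12) gives $V=ce_1+O(s^{-2})$ for a constant $c$. Hence $\psi=cb+O(1)$ on $\Gamma$.

The set $D\cap\{b\le2\}$ is now known to be bounded. So (5.5) gives

$$E(R):=\int_{D\cap B_R}|\nabla\psi|^2\,dm\le C\Big(1+\sup_{D\cap B_R}|\psi|\Big).\tag{5.13}$$

By (5.4), $E(R)\le CR^2$ for large $R$. In the box $\{R<b<2R,\ 0<f(b)-a<\frac12R\sin\mu\}$, the radius $r$ is comparable to $R$. The trace and Poincaré inequalities in this box give

$$\inf_{c'}\int_R^{2R}|\psi(f(b),b)-c'|^2\,db\le CE(CR)\le CR^2.$$

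If $c\ne0$, the left side is of order $R^3$. Therefore $c=0$, and $|\nabla\psi|\le C|x|^{-2}$ on $\Gamma$.

Let $x\in\Omega$ with $|x|=R$ large. In the ball of radius $R/2$ about $x$, the function $(|\nabla\psi|-CR^{-2})_+$, extended by zero outside $\Omega$, is subharmonic. Hence

$$|\nabla\psi(x)|\le CR^{-2}+CR^{-3/2}E(2R)^{1/2}.\tag{5.14}$$

We use (5.14) and (5.13) in turn, integrating along rays from $0$. From $E(R)\le CR^2$ we get $\nabla\psi=O(|x|^{-1/2})$. Then $E(R)\le CR^{1/2}$, so $\nabla\psi=O(|x|^{-5/4})$. Then $\psi$ is bounded, so $\nabla\psi\in L^2$ and $\nabla\psi=O(|x|^{-3/2})$.

It follows that $\psi$ has a limit at infinity. By (2.1), $P+\psi\to0$. Since $P=0$ on $\Gamma$, both $\psi$ and $P$ tend to $0$.

By (5.12),

$$\frac d{ds}\psi(\zeta(s))=\int_s^\infty s'\kappa(s')\,\mathbf n(s')\cdot\zeta'(s)\,ds'=O(s^{-5}),$$

so $\psi=O(|x|^{-4})$ on $\Gamma$. Let $Y>0$ be the first Dirichlet eigenfunction of the cap $\{\vartheta>\alpha/2\}$. This cap is larger than a hemisphere, so the eigenvalue is $\lambda(\lambda+1)$ with $0<\lambda<1$. Comparing $\pm\psi$ with the harmonic function $C|x|^{-1-\lambda}Y$ in $\Omega\setminus B_R$, we get $\psi=O(|x|^{-1-\lambda})$. This proves part 1.

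Finally, let $\eta_R=\eta(|x|/R)$, where $\eta$ is a smooth cutoff equal to $1$ near $0$. By Green's identity, as $R\to\infty$,

$$\int_{\partial D}g\,\eta_R\,r\,ds=\int_\Gamma\psi\,\partial_{\mathbf n}\eta_R\,r\,ds-\int_D\psi\,\Delta\eta_R\,dm\to0.$$

Part 3 follows from (3.3). □

It remains to prove part 4. By part 1, the set $\{u<1\}$ is bounded. For $0<t<1$ we multiply $\Delta\chi=3$ by $\varphi=(\min(t^{-3},u^{-3})-1)_+$ and integrate. Since $|\nabla u|\le1$,

$$\int_D\varphi\,dm=\int_{\{t<u<1\}}u^{-3}|\nabla u|^2\,dm\le\int_{\{t<u<1\}}u^{-3}\,dm.$$

This says that $m(\{u\le t\})\le t^3m(\{u<1\})$.

Let $\zeta(s)=(f(b),b)$ with $s$ small. The parallelogram $(f(b)-s,f(b))\times(0,b)$ lies in $D$ and has measure at least $sb/C$. By (5.11), $u\le Cs$ on it. So $sb\le Cs^3$, that is, $b\le Cs^2$. This completes the proof of Theorem 3.1. □

### 5.5. The blunt cone

We prove Theorem 3.2. In this section constants do not depend on $\epsilon$.

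We pass to the variable $\epsilon(x-\mathbf k)$ and let $\Psi=\epsilon\psi$. We keep the letters $x,r,z,s,D,\Gamma,\Omega$ for the rescaled objects, and write $c_\epsilon=\epsilon r_*$, $R_\epsilon=\epsilon r_A$. The wall is now $z=\epsilon(r-1)$, and the undisturbed surface is $z=0$.

The turnover point divides $\Gamma$ into an upper branch, which ends at $A$, and a lower branch $z=\epsilon h(r)$, $r\ge c_\epsilon$. The function $h$ is convex and decreases to $0$. The Neumann datum $g=\partial_{\mathbf n}\Psi$ satisfies $g\,ds=-dr$ on the wall and $g\,ds=(h-rh')\,dr$ on the lower branch.

*Step 1: bounds.* The turnover point lies below the wall. By part 3 of Theorem 3.1, $m(D\cap\{z>0\})=\epsilon/6$. Discarding the jet between the upper branch and the wall, we get

$$0<h(c_\epsilon)<c_\epsilon-1,\qquad\frac{c_\epsilon^3}3-\frac{c_\epsilon^2}2+\int_{c_\epsilon}^\infty h\,r\,dr\le0.\tag{5.15}$$

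So $1<c_\epsilon<3/2$ and $h<1/2$.

By part 2, $2\epsilon\Psi=|x|^2-s^2$ on $\Gamma$. Hence $r-s\to0$ at infinity, and on the lower branch

$$0\le r-s=\int_r^\infty\Big(\sqrt{1+\epsilon^2h'^2}-1\Big)\le\min\big(\epsilon h,\tfrac12\epsilon^2h|h'|\big).$$

So the length of the upper branch lies in $[c_\epsilon-\epsilon/2,\,c_\epsilon]$. Both $r$ and $z$ are monotone on that branch, and $0<z\le\epsilon(R_\epsilon-1)$ there. Therefore

$$2c_\epsilon-3\epsilon\le R_\epsilon\le2c_\epsilon<3.\tag{5.16}$$

By convexity, $|h'(r)|\le1/(r-c_\epsilon)$. So for $0<\delta<1$,

$$0\le\Psi\le\tfrac12\epsilon\,(rh|h'|+h^2)\le C\epsilon/\delta\quad\text{on the lower branch, for }r\ge c_\epsilon+\delta.\tag{5.17}$$

The total flux is zero and $g\ge0$ on $\Gamma$, so $\int_{\partial D}|g|\,r\,ds=R_\epsilon^2<9$. We test the equation with a truncation of $\Psi$, which the decay in part 1 permits. This gives

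$$\int_{\{|\Psi|<\lambda\}}|\nabla\Psi|^2\,dm\le9\lambda\qquad\text{for all }\lambda>0.\tag{5.18}$$

*Step 2: convergence of the potential.* It suffices to prove the limits along a subsequence of any given sequence $\epsilon\to0$. So we may assume that $c_\epsilon\to c$, and that $h\to h_0$ locally uniformly on $(c,\infty)$.

Let $\Psi_0$ be the classical potential of a moving disc of radius $c$. It is harmonic in $\{z<0\}$ and vanishes at infinity. It is smooth up to the boundary except at the rim, where its gradient is $O(\operatorname{dist}^{-1/2})$. On $z=0$,

$$\begin{aligned}\Psi_0&=-\tfrac2\pi\sqrt{c^2-r^2},&\partial_z\Psi_0&=-1&&\text{for }r<c,\\ \Psi_0&=0,&\partial_z\Psi_0&=g_0(r):=\tfrac2\pi\Big(\tfrac c{\sqrt{r^2-c^2}}-\arcsin\tfrac cr\Big)&&\text{for }r>c.\end{aligned}$$

Consider the main body of fluid, $\{r<c_\epsilon,\ z<\epsilon(r-1)\}\cup\{r\ge c_\epsilon,\ z<\epsilon h(r)\}$. Let $D^\tau$ be its part outside the closed disc of radius $\tau$ about $(c,0)$. We claim that

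$$\sup_{D^\tau}|\Psi(r,z)-\Psi_0(r,z-\epsilon)|\to0\qquad\text{for each }\tau>0.\tag{5.19}$$

We use the Courant–Lebesgue argument. Fix a small $\delta>0$ and let $\lambda=500/\log(1/\delta)$. For $\delta^2\le\tau\le\delta$ and $\epsilon$ small, the circular part of $\partial D^\tau$ is an arc from the wall to the lower branch. By (5.17), $|\Psi|\le\lambda/2$ at its end on the lower branch.

Suppose $|\Psi|$ reaches $\lambda$ on every one of these arcs. Then on the arc of radius $\tau$, the integral of $|\nabla\Psi|^2$ over $\{|\Psi|<\lambda\}$ is at least $\lambda^2/(8\pi\tau)$. Since $r\ge1/2$ there, (5.18) gives $\lambda^2\log(1/\delta)\le144\pi\lambda$, which is false. So $|\Psi|\le\lambda$ on one of the arcs.

In the corresponding domain $D^\tau$ we compare $\Psi$ with

$$\Psi^\pm=(1\mp\delta)\Psi_0(r,z-\epsilon)\pm2\lambda.$$

For $\epsilon$ small, $|\Psi_0(r,z-\epsilon)|\le C\sqrt\delta<\lambda/2$ on the arc and on the lower branch beyond it. So $\Psi^-<\Psi<\Psi^+$ there, and also near infinity. On the wall, $\partial_{\mathbf n}\Psi\to-1$ and $\partial_{\mathbf n}\Psi^\pm\to-1\pm\delta$ uniformly. By the maximum principle, $\Psi^-\le\Psi\le\Psi^+$ in $D^\tau$ for $\epsilon$ small. Letting $\delta\to0$ proves (5.19).

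*Step 3: the radius.* Let $\varphi$ be smooth and supported in a small disc about a point $(r_1,0)$, $r_1>c$. Green's identity in $D^\tau$, with $\tau$ small, gives

$$\int(h-rh')\,\varphi\,r\,dr=\int\Psi\,\partial_{\mathbf n}\varphi\,r\,ds-\int_{D^\tau}\Psi\,\Delta\varphi\,dm,$$

where the line integrals are over the lower branch. By (5.17) and (5.19), the right side tends to $\int g_0\,\varphi(r,0)\,r\,dr$. Hence $h_0-rh_0'=g_0$. Since $h_0$ is bounded,

$$h_0(r)=r\int_r^\infty g_0(y)\,y^{-2}\,dy,\qquad h_0(c+)=\frac2\pi\int_0^1\Big(\frac t{\sqrt{1-t^2}}-\arcsin t\Big)dt=\frac4\pi-1.$$

The first part of (5.15) now gives $c\ge4/\pi$.

Next, $\int_c^\infty g_0\,r\,dr=c^2/2$. Integrating $h_0-rh_0'=g_0$ against $r\,dr$, we get

$$3\int_c^\infty h_0\,r\,dr+c^2h_0(c+)=\frac{c^2}2,\qquad\text{so}\qquad\int_c^\infty h_0\,r\,dr=\frac{c^2}2-\frac{4c^2}{3\pi}.$$

The second part of (5.15) and Fatou's lemma give $c\le4/\pi$. Thus $c=4/\pi$, and $R_\epsilon\to8/\pi$ by (5.16).

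*Step 4: the force.* Let $Q=\epsilon P=x\cdot\nabla\Psi-\Psi-\frac\epsilon2|\nabla\Psi|^2$. A direct calculation shows that

$$W=Q\,\mathbf k-\Psi_z\,(x-\epsilon\nabla\Psi)+3z\nabla\Psi$$

is divergence free in $\Omega$. On $\partial\Omega$ we have $W\cdot\mathbf n=Q\,\mathbf k\cdot\mathbf n+3zg$ and $|z|\le2\epsilon$. Also $Q=0$ on the free surface. So for $\eta\in C_c^\infty(R^3)$ equal to $1$ on $B_4$,

$$\epsilon^3F=\int_\Omega W\cdot\nabla\eta+O(\epsilon).$$

On the support of $\nabla\eta$, $\Psi$ is bounded by (5.19), so $\nabla\Psi$ is bounded in $L^2$ there by (5.18). Moreover $\nabla\Psi\to\nabla\Psi_0$ locally uniformly in $\{z<0\}$. The quadratic terms in $W$ carry a factor $\epsilon$, so we can pass to the limit.

Let $W_0$ be the field $W$ with $\Psi=\Psi_0$ and $\epsilon=0$. It is divergence free, and its singularity at the rim carries no flux. Therefore

$$\epsilon^3F\to\int_{z<0}W_0\cdot\nabla\eta=\int_{\{z=0,\,r<c\}}(r\partial_r\Psi_0-\Psi_0)\,dS=-3\int_{\{z=0\}}\Psi_0\,dS=4c^3=\frac{256}{\pi^3}.$$

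This completes the proof of Theorem 3.2. □
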